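\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fc}{\mathfrak c}
\newcommand{\eps}{\varepsilon}
\newcommand{\Or}{\operatorname{O}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\len}{\operatorname{length}}

\title{A mass formula for quadratic spaces over a polynomial extension
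of a ring of integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify and count the quadratic $A[T]$-spaces of Witt index zero, where
$A$ is a ring of $S$-integers in a global field of characteristic not $2$.
Such a space has a conductor, which is trivial exactly when the space is
extended from $A$. There are finitely many spaces with given conductor and
given reduction modulo $T$, and the Dirichlet series which counts them is an
explicit infinite product of zeta and $L$-functions. For $A=\Z$ this extends
the Minkowski--Siegel mass formula to positive definite even unimodular
lattices over $\Z[T]$, and determines their class number asymptotically. The
proof uses the Dickson--Siegel--Eichler--Roy transformations over regular
local rings of dimension two.
\end{abstract}

\section{Introduction}

Let $A$ be a regular ring, let $Q$ be a quadratic space over $A[T]$, and put
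$L=Q/TQ$. The quadratic analogue of Serre's problem asks for a description of
$Q$ in terms of $L$. If the Witt index of $L$ is large, one expects $Q$ to be
extended from $A$. Assuming $2$ invertible, A.~A.~Suslin and V.~I.~Kopeiko
\cite{SK} proved this for Witt index $>\dim A$. A.~A.~Ambily and R.~A.~Rao
\cite{AR} lowered the bound to $\dim A$ for equicharacteristic regular local
rings. It is now known that Witt index $\ge1$ suffices. This follows from the
work of K.~\v Cesnavi\v cius \cite{Ce} when $A$ contains a field, and from
that of F.~Liu \cite{Liu} when $A$ is geometrically regular over a Dedekind
ring. In particular, every indefinite quadratic space over $\Z[T]$ is
extended.

Witt index zero is different. R.~Parimala \cite{Pa} found positive definite
spaces over $\mathbb R[X][T]$ which are not extended. Further constructions
over fields were given in \cite{KO,KPS,Ra}, and I.~Hambleton and P.~Teichner
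\cite{HT} wrote down a non-extended definite unimodular form over $\Z[T]$. So
in this case the question is what the spaces are, and how many of them there
are.

In this article we answer this question for rings of $S$-integers, in every
rank and for every discriminant (Theorems \ref{LG} and \ref{main}). Here is
the answer for $A=\Z$. Let $Q$ be a positive definite even unimodular lattice
of rank $n=2m$ over $\Z[T]$, with quadratic form $\varphi$. Then the group
\[
 Q[T^{-1}]\big/\bigl(Q+\{x\in Q[T^{-1}]:\deg\varphi(x)<0\}\bigr)
\]
is finite of square order $c(Q)^2$, and $c(Q)=1$ if and only if $Q$ is
extended. Each value of $c(Q)$ is taken by finitely many isometry classes, and
\begin{equation}\label{intro}
 \sum_{Q}\frac{c(Q)^{-s}}{|\Or(Q)|}
 =\mu_n\prod_{k=1}^{\infty}\ \prod_{d}
 \frac{\zeta\bigl(k(s-n+2)-d\bigr)}{\zeta\bigl(k(s-n+2)+d\bigr)} .
\end{equation}
Here $d$ runs through the list $1,3,\dots,n-3,\,m-1$, and
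\[
 \mu_n=\frac{|B_m|}{n}\prod_{j=1}^{m-1}\frac{|B_{2j}|}{4j}
\]
is the Minkowski--Siegel mass of the even unimodular lattices of rank $n$ over
$\Z$. Thus the classical mass is the first coefficient of \eqref{intro}. We
deduce that the number of classes with $c(Q)\le X$ is asymptotic to an
explicit multiple of $X^{2n-4}$, and that almost all classes have
automorphism group $\{\pm1\}$ (Theorem \ref{asym}).

We outline the proof. An anisotropic space has no non-constant automorphisms
over a polynomial ring, and this makes the problem local at the primes of $A$
(\S5). Patching at primes where the form becomes isotropic is an old idea; see
\cite{KPS,Ra}. At a prime with completed local ring $\fo$, we must count the
quadratic bundles on $\PP^1_{\fo}$ which are constant on the generic fibre. We
do this by induction on the rank (\S4). A constant isotropic vector is a
section of such a bundle with finitely many zeros, and the bundle is recovered
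from one of smaller rank by an elementary transformation with poles at these
zeros. The count becomes an Euler product over the closed points of
$\PP^1_\fo$. Its factors are computed in \S3, using M.~Kneser's neighbours
\cite{Kn} over a ring of dimension two.

Infinite products of this kind are known in the theory of loop groups. They
occur in M.~Kapranov's work on bundles over surfaces \cite{Ka}, and in the
affine Gindikin--Karpelevich formula of \cite{BFK,BGKP}. When the local
orthogonal group is split, Theorem \ref{local} is a parabolic form of the
latter formula, which suggested the shape of \eqref{intro}. The proofs of that
formula rest on Uhlenbeck spaces, or on the affine Macdonald formula and the
Macdonald--Cherednik constant term identity. Our proof uses none of these, and
it covers the non-split groups, which are needed when the discriminant is not
trivial.

Finally, we count only in one variable. For odd unimodular lattices over
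$\Z[T]$ we obtain every Euler factor except the one at $2$
(Remark \ref{odd}).

\section{Preliminaries}

A \emph{quadratic space} over a commutative ring $R$ is a finitely generated
projective module with a quadratic form $\varphi$ whose polar form
$\langle x,y\rangle=\varphi(x+y)-\varphi(x)-\varphi(y)$ is non-singular. We do
not assume that $2$ is a unit; if it is not, the rank is even. The hyperbolic
plane $H$ has a basis $e,f$ with $\varphi(e)=\varphi(f)=0$ and
$\langle e,f\rangle=1$.

Let $N$ be a quadratic space and $w\in N$. The
\emph{Dickson--Siegel--Eichler--Roy transformation} $E_w$ of $H\perp N$ (see
\cite{Roy,AR}) is the isometry
\[
 E_w(e)=e,\qquad E_w(f)=f+w-\varphi(w)e,\qquad
 E_w(z)=z-\langle z,w\rangle e\quad(z\in N).
\]
One has $E_wE_{w'}=E_{w+w'}$. Every isotropic vector $f'$ with
$\langle e,f'\rangle=1$ is $E_w(f)$ for a unique $w$. Hence the $E_w$ are
exactly the isometries which fix $e$ and induce the identity on
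$e^\perp/Re=N$.

Let $R$ be a domain and $V$ a quadratic space over its field of fractions. An
\emph{$R$-model} of $V$ is an $R$-submodule which spans $V$ and is a quadratic
space over $R$. A model is its own dual, so an inclusion between two models is
an equality.

\begin{lemma}\label{iwasawa}
Let $D$ be a discrete valuation ring with uniformizer $\pi$, and let
$V=H\perp W$ be a quadratic space over its field of fractions. Every $D$-model
of $V$ has the form
\[
 M=E_w\bigl(D\pi^ae\oplus D\pi^{-a}f\oplus N\bigr),
\]
where $a\in\Z$, $N$ is a $D$-model of $W$ and $w\in W$. The integer $a$ and
the model $N$ are unique, and $w$ is determined exactly modulo $\pi^aN$.
\end{lemma}

\begin{proof}
Let $e'=\pi^ae$ be primitive in $M$. Choose $f'\in M$ with
$\langle e',f'\rangle=1$. Subtracting $\varphi(f')e'$, we may assume that $f'$
is isotropic, so $f'=\pi^{-a}E_w(f)$. Then $E_{-w}M$ contains the hyperbolic
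plane spanned by $\pi^ae$ and $\pi^{-a}f$, which splits off. The model $N$ is
the image of $M\cap e^\perp$ in $W$. Finally, $E_w$ preserves
$D\pi^ae\oplus D\pi^{-a}f\oplus N$ if and only if $w\in\pi^aN$.
\end{proof}

\begin{notation}\label{not}
Let $N$ be a quadratic space of even rank over a local ring with finite
residue field. We put $\eps(N)=1$ if the reduction of $N$ is hyperbolic, and
$\eps(N)=-1$ otherwise. The first case occurs exactly when the discriminant
algebra of the reduction is split.

Suppose now that the ring is a complete discrete valuation ring. By Hensel's
lemma, every space of rank $\ge3$ contains $H$. A space $N$ of even rank has
$\eps(N)=1$ if and only if it is hyperbolic over the field of fractions. Thus
all models of a given space have the same $\eps$. Being self-dual, they also
have the same Haar measure.
\end{notation}

\begin{lemma}\label{swap}
Let $\fo$ be the ring of integers of a non-archimedean local field of
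characteristic not $2$. Any two $\fo$-models of a quadratic space $W$ are
interchanged by an element of $\Or(W)$.
\end{lemma}

\begin{proof}
Models are maximal lattices. By \cite[91:2]{OM}, there are mutually orthogonal
hyperbolic pairs $e_i,f_i$ and a lattice $N_0$ such that the two models are
$N_0\perp\bigoplus(\fo e_i\oplus\fo f_i)$ and
$N_0\perp\bigoplus(\fo\pi^{a_i}e_i\oplus\fo\pi^{-a_i}f_i)$. Take the isometry
which fixes $N_0$ and sends $e_i$ to $\pi^{-a_i}f_i$ and $f_i$ to
$\pi^{a_i}e_i$.
\end{proof}

We also need the following classical series.

\begin{lemma}\label{siegel}
Let $D$ be a complete discrete valuation ring with uniformizer $y$ and residue
field of order $q$. Let $N$ be a quadratic $D$-space of rank $r\ge1$. For
$w\in N_y/N$, let $\delta(w)$ be the least $i\ge0$ such that $y^iw\in N$ and
$y^i\varphi(w)\in D$. Then $\sum_wz^{\delta(w)}$ is equal to
\[
 b(z)=
 \begin{cases}
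 \dfrac{(1-z)(1-\eps q^{r/2-1}z)}{(1-q^{r-1}z)(1-\eps q^{r/2}z)}
   &\text{if $r$ is even and }\eps=\eps(N),\\[3ex]
 \dfrac{(1-z)(1-q^{r-1}z^2)}{(1-q^{r-1}z)(1-q^{r}z^2)}
   &\text{if $r$ is odd.}
 \end{cases}
\]
\end{lemma}

\begin{proof}
Let $I$ be the number of non-zero isotropic vectors of $N/yN$. Then
$I+1-q^{r-1}$ is $\eps(q^{r/2}-q^{r/2-1})$ for even $r$, and $0$ for odd $r$.
Write a non-zero $w$ as $y^{-a}u$, with $a\ge1$ and $u$ primitive modulo
$y^a$. Then $\delta(w)=\max(a,\,2a-\operatorname{ord}\varphi(u))$. There are
$(q^r-1-I)q^{r(a-1)}$ classes $u$ with $\varphi(u)$ a unit. By Hensel's lemma,
there are $Iq^{r(a-1)-(j-1)}$ classes with $\varphi(u)\in y^jD$, for
$1\le j\le a$. Summing the geometric series gives
\[
 1+\frac{(q^r-1-I)z^2}{1-q^rz^2}
  +\frac{Iz(1-q^{r-1}z^2)}{(1-q^{r-1}z)(1-q^rz^2)}
 =\frac{(1-z)\bigl(1+(I+1-q^{r-1})z-q^{r-1}z^2\bigr)}
       {(1-q^{r-1}z)(1-q^rz^2)},
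\]
which is $b(z)$.
\end{proof}

\section{Isotropic vectors over a regular local ring of dimension two}

In this section, $R$ is a regular local ring of dimension two with residue
field of order $q$, $U$ is its punctured spectrum, and $N$ is a quadratic
$R$-space of rank $r\ge1$. Finitely generated reflexive $R$-modules are free,
so a quadratic bundle on $U$ extends uniquely to a quadratic $R$-space.

\begin{definition}
A \emph{hyperbolic extension} of $N$ (compare \cite{Ku}) consists of a
quadratic $R$-space $P$, an isotropic vector $e\in P$ which is unimodular at
every point of $U$, and an isometry $e^\perp/Re\simeq N$ over $U$. We write
$\cH(N)$ for the set of their isomorphism classes.
\end{definition}

Let $x,y$ be a regular system of parameters. Over each of $R_x$ and $R_y$, a
hyperbolic extension is isomorphic to $H\perp N$, and its automorphisms are
the $E_w$. Therefore
\[
 \cH(N)=H^1(U,N)=N_{xy}/(N_x+N_y),
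\]
where the class of $w\in N_{xy}$ corresponds to
\begin{equation}\label{Pw}
 P_w=(H\perp N)_x\cap E_w(H\perp N)_y .
\end{equation}
In particular, $\cH(N)$ is an $R$-module. Each of its elements is killed by a
power of $x$.

Let $\omega\in\cH(N)$ be the class of $(P,e)$. Then $e^\perp/Re$ is a
submodule of $N$ of finite colength. We put
\begin{equation}\label{defc}
 2c(\omega)=\len\bigl(R/\langle P,e\rangle\bigr)
           +\len\bigl(N/(e^\perp/Re)\bigr).
\end{equation}
We denote by $d_x(\omega)$ the largest $d$ such that the image of $e$ in
$P/xP$ is divisible by $y^d$. Note that $c(\omega)$ does not depend on the
choice of parameters. Neither $\cH(N)$ nor these invariants change when $R$ is
completed, so we assume in the proofs that $R$ is complete. Put
$\bar R=R/xR$.

\begin{lemma}\label{step}
For $\omega\in\cH(N)$ we have $c(\omega)=c(x\omega)+d_x(\omega)$. In
particular, $c(\omega)$ is an integer.
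\end{lemma}

\begin{proof}
Let $P=P_w$ represent $\omega$, and put $d=d_x(\omega)$. Modulo $x$, the
vector $e$ is $y^d$ times a unimodular isotropic vector. Lift the latter to an
isotropic vector $u\in P$ by Hensel's lemma, and write
$P=(Ru\oplus Ru^*)\perp P_0$ with $u,u^*$ a hyperbolic pair. Since
$\varphi(e)=0$, we have
\[
 e=au+xp+x^2a'u^*,\qquad a,a'\in R,\quad p\in P_0,\quad a\equiv y^d\bmod x .
\]
Consider the neighbour
\[
 P'=(Rx^{-1}u\oplus Rxu^*)\perp P_0 .
\]
It contains $x^{-1}e$, and $P'_x=P_x$. At the prime $xR$, it is generated by
$x^{-1}e$ and the vectors $v\in P$ with $\langle v,e\rangle\in xR$. Hence it
coincides there with $E_w(Rx^{-1}e\oplus Rxf\oplus N)$. Let $h$ be the
isometry which fixes $N$ and sends $e$ to $xe$ and $f$ to $x^{-1}f$. Then
$hE_wh^{-1}=E_{xw}$. So $hP'$ and $P_{xw}$ agree at all primes of height one,
and are equal. Thus $(P',x^{-1}e)$ represents $x\omega$.

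Now consider the complexes in degrees $-1,0,1$
\[
 C=[R\to P\to R],\qquad C'=[x^{-1}R\to P'\to xR],\qquad
 C''=[R\to P\cap P'\to xR],
\]
whose differentials are multiplication by $e$ and pairing with $e$. The
modules $H^0(C)$ and $H^0(C')$ are submodules of $N$, and
\[
 2c(\omega)-2c(x\omega)=\len\bigl(H^0(C')/H^0(C)\bigr)
   +\len H^1(C)-\len H^1(C'),
\]
provided that $H^0(C)\subset H^0(C')$. We have
$C/C''=[0\to\bar R\xrightarrow{a}\bar R]$. This gives $H^0(C)=H^0(C'')$ and
$\len H^1(C)=\len H^1(C'')+d$. We also have
$C'/C''=[\bar R\xrightarrow{a}\bar R\to0]$, which gives an exact sequence
\[
 0\to H^0(C'')\to H^0(C')\to\bar R/a\bar R\to H^1(C'')\to H^1(C')\to0 .
\]
The inclusion follows, and $2c(\omega)-2c(x\omega)=2d$. The last assertion
holds because $c(0)=0$.
\end{proof}

\begin{lemma}\label{fibre}
Let $b(z)$ be the series of Lemma \ref{siegel} for $N/xN$. For every
$\omega'\in\cH(N)$,
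\[
 \sum_{x\omega=\omega'}z^{d_x(\omega)}=(q^rz)^{d_x(\omega')}\,b(z).
\]
\end{lemma}

\begin{proof}
Put $\bar N=N/xN$, $\bar W=\bar N_y$ and $d'=d_x(\omega')$. Let $w'$ represent
$\omega'$. The solutions $\omega$ of $x\omega=\omega'$ are the classes of
$w=x^{-1}(w'+v)$ with $v\in N_y$. They correspond bijectively to the classes
$\bar v\in\bar W/\bar N$.

Keep the notation of the last proof. The image of $xP$ in $P'/xP'$ is spanned
by the primitive vector $xu^*$. Its pairing with $x^{-1}e$ is $a$, which has
valuation $d_x(\omega)$ in $\bar R$. Over $\bar R_y$, the same image is
spanned by $xE_w(f)$, and $h$ carries this vector to $E_{w'+v}(f)$.

We have $hP'=P_{w'+v}=P_{w'}$. By means of $E_{-w'}$, identify
$P_{w'}/xP_{w'}$ with an $\bar R$-model $\bar P$ of $H\perp\bar W$. This model
does not depend on $v$. We have just seen that $d_x(\omega)$ is the least $j$
with $y^jE_{\bar v}(f)\in\bar P$. By Lemma \ref{iwasawa},
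\[
 \bar P=E_\beta\bigl(\bar Ry^{-d'}e\oplus\bar Ry^{d'}f\oplus N'\bigr)
\]
for some $\beta\in\bar W$ and some model $N'$ of $\bar W$. The condition on
$j$ therefore reads
\[
 j\ge d',\qquad y^j(\bar v-\beta)\in N',\qquad
 y^{j+d'}\varphi(\bar v-\beta)\in\bar R .
\]
Hence $d_x(\omega)=d'+\delta\bigl(y^{d'}(\bar v-\beta)\bigr)$, where $\delta$
is formed with respect to $N'$.

Give $\bar W$ the Haar measure for which $\bar N$, and so also $N'$, has
measure one. The sum in the lemma is the integral of $z^{d_x(\omega)}$ over
$\bar v\in\bar W$. A change of variables turns it into
$(q^rz)^{d'}\int_{\bar W}z^{\delta}$. The last integral is $b(z)$, by
Lemma \ref{siegel} and Notation \ref{not}.
\end{proof}

\begin{corollary}\label{Phi}
For every regular parameter $x$ of $R$,
\[
 \Phi(t,z):=\sum_{\omega\in\cH(N)}t^{c(\omega)}z^{d_x(\omega)}
 =\prod_{k\ge1}b\bigl(q^{r(k-1)}t^kz\bigr).
\]
\end{corollary}

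\begin{proof}
Let $\Phi_j$ be the same sum taken over the $\omega$ with $x^j\omega=0$. Then
$\Phi_0=1$, and the two lemmas give $\Phi_j(t,z)=b(tz)\,\Phi_{j-1}(t,q^rtz)$.
So $\Phi_j$ is the product of the first $j$ factors. Let $j$ tend to infinity.
\end{proof}

\section{Quadratic bundles on the projective line}

In this section, $K$ is a non-archimedean local field of characteristic not
$2$, with ring of integers $\fo$, uniformizer $\pi$ and residue field $\kappa$
of order $q$. Let $X=\PP^1_\fo$, with coordinate $T$. The local ring of $X$ at
the generic point of the closed fibre is $D=\fo[T]_{(\pi)}$.

Let $L$ be a quadratic $\fo$-space of rank $n\ge1$, and put $V=L\otimes K$.
Denote by $\cX(V)$ the set of $D$-models of $V(T)=V\otimes K(T)$. For
$M\in\cX(V)$, let $\cE_M$ be the sheaf of those sections of
$V\otimes\cO_{X_K}$ which lie in $M$. It is coherent and reflexive on the
regular surface $X$, hence locally free. It is a quadratic bundle, since this
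can be checked in codimension one. Its restriction to the section $T=0$ is an
$\fo$-model $M(0)$ of $V$.

As $\cE_M$ is constant on $X_K$, we have $H^0(\cE_M)=M\cap V$ and
$H^0(\cE_M(-1))=0$, and $H^1(\cE_M(-1))$ has finite length. We put
\[
 2c(M)=\len_\fo H^1(X,\cE_M(-1)).
\]
Restriction to $T=0$ gives an exact sequence
\begin{equation}\label{four}
 0\to H^0(\cE_M)\to M(0)\to H^1(\cE_M(-1))\to H^1(\cE_M)\to0 .
\end{equation}

\begin{theorem}\label{local}
For every $M\in\cX(V)$, the number $c(M)$ is an integer. Put
\[
 Z_L(t)=\sum_{M(0)=L}t^{c(M)},\qquad \tau=q^{n-2}t,\qquad
 [d,\eps]_k=\frac{1-\eps q^{-d}\tau^k}{1-\eps q^{d}\tau^k}.
\]
Then $Z_L(t)$ has finite coefficients, and
\[
 Z_L(t)=
 \begin{cases}
 \displaystyle\prod_{k\ge1}\Bigl([m-1,\eps(L)]_k\prod_{j=1}^{m-1}[2j-1,1]_k\Bigr)
   &\text{if }n=2m,\\[3ex]
 \displaystyle\prod_{k\ge1}\prod_{j=1}^{m}[2j-1,1]_{2k}\,[2j-2,1]_{2k-1}
   &\text{if }n=2m+1 .
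 \end{cases}
\]
\end{theorem}

\begin{proof}
We use induction on $n$. Let $n\le2$. If $L/\pi L$ is anisotropic, it remains
so over $\kappa(T)$. Then $L\otimes D=\{x:\varphi(x)\in D\}$ is the only
model. Otherwise $L=H$, and the models are $D\pi^ae\oplus D\pi^{-a}f$. In both
cases $c$ vanishes identically and $Z_L=1$, as asserted.

Now let $n\ge3$. Write $L=H\perp L_1$, $W=L_1\otimes K$ and $r=n-2$. Let $h$
be the isometry of $V$ which fixes $W$ and sends $e$ to $\pi e$ and $f$ to
$\pi^{-1}f$. By Lemma \ref{iwasawa}, every element of $\cX(V)$ is uniquely of
the form $h^aM$, where
\begin{equation}\label{normal}
 M=E_w(De\oplus Df\oplus N),\qquad N\in\cX(W),\quad w\in W(T)/N .
\end{equation}
Since $c(h^aM)=c(M)$, we have to count the models \eqref{normal} for which
$M(0)=h^{-a}L$ for some $a$. We first fix $N$, and write $\cN=\cE_N$.

\medskip\noindent\textbf{Step 1: the principal parts of $w$.}
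Let $\cT=(W\otimes\cO_{X_K})/\cN$. This sheaf is the union of the sheaves
$\pi^{-j}\cN/\cN$. It is supported on the closed fibre, has no sections
supported at closed points, and has generic stalk $W(T)/N$. Let $v$ be a
closed point, and let $\pi,y$ be a regular system of parameters of
$\cO_{X,v}$. Then $W(T)/N=(\cN_v)_{\pi y}/(\cN_v)_y$, and its quotient by
$\cT_v$ is $\cH(\cN_v)$. Denote by $\omega_v$ the image of $w$ in this
quotient. Comparing with \eqref{Pw} at the primes of height one, we see that
$\omega_v$ is the class of the hyperbolic extension $((\cE_M)_v,e)$.

Since $H^1(X_K,\cO)=0$ and $H^2(X,\cN)=0$, we have $H^1(X,\cT)=0$. Thus there
are exact sequences
\begin{gather}
 0\to H^0(\cT)\to W(T)/N\to\bigoplus_v\cH(\cN_v)\to0,\label{cousin}\\
 0\to W/H^0(\cN)\to H^0(\cT)\to H^1(\cN)\to0.\label{kernel}
\end{gather}
In particular, the $\omega_v$ can be prescribed independently.

\medskip\noindent\textbf{Step 2: the invariant $c(M)$.}
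The vector $e$ is a global section of $\cE_M$. The filtration
$\cO_Xe\subset e^\perp\subset\cE_M$ has as its quotients $\cO_X$, a subsheaf
of $\cN$, and the ideal $\langle\cE_M,e\rangle$ of $\cO_X$. At $v$, the last
two have the colengths which occur in \eqref{defc}. Twist by $\cO(-1)$ and
take Euler characteristics, measured by length over $\fo$. As $\cO_X(-1)$ has
no cohomology, we obtain
\begin{equation}\label{additive}
 c(M)=c(N)+\sum_v\deg(v)\,c(\omega_v).
\end{equation}
By induction and Lemma \ref{step}, this is an integer.

\medskip\noindent\textbf{Step 3: the condition at $T=0$.}
Let $o$ be the closed point $(\pi,T)$, and put $d=d_T(\omega_o)$. By
Lemma \ref{iwasawa},
\[
 M(0)=E_\beta\bigl(\fo\pi^{-d}e\oplus\fo\pi^df\oplus\lambda\bigr),
\]
where $\lambda$ is an $\fo$-model of $W$ and $\beta\in W/\pi^{-d}\lambda$. If
we add to $w$ an element $w_1\in(\cN_o)_\pi$, then $M(0)$ is replaced by
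$E_{w_1(0)}M(0)$. Hence $\lambda=\lambda(N,\omega_o)$ depends only on $N$ and
$\omega_o$. Our condition on $M(0)$ says that $\lambda=L_1$ and $\beta=0$.

Fix a family $(\omega_v)$ with $\lambda(N,\omega_o)=L_1$. By \eqref{cousin}
and \eqref{kernel}, the corresponding elements $w$ form $|H^1(\cN)|$ orbits
under translation by $W$, each with stabilizer $H^0(\cN)$. Translating $w$ by
a constant vector translates $\beta$ by the same vector. So
$H^0(\cN)\subset\pi^{-d}L_1$, and the number of $w$ with $\beta=0$ is
\begin{equation}\label{count}
 |H^1(\cN)|\,[\pi^{-d}L_1:H^0(\cN)]
 =q^{rd}\,|H^1(\cN)|\,[N(0):H^0(\cN)]=q^{rd+2c(N)} .
\end{equation}
The first equality holds because $L_1$ and $N(0)$ have the same measure. The
second is \eqref{four}.

\medskip\noindent\textbf{Step 4: summation.}
Let $\Phi_v$ be the series of Corollary \ref{Phi} for $\cN_v$. It does not
depend on $N$. This is clear for odd $r$. For even $r$, the discriminant
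algebras of $\cN$ and $L_1\otimes\cO_X$ are \'etale over the normal scheme $X$
and agree generically, so they are isomorphic. Hence
$\eps(\cN_v)=\eps^{\deg v}$, where $\eps=\eps(L_1)=\eps(L)$.

For $\fo$-models $\lambda_1,\lambda_2$ of $W$, put
\[
 S(\lambda_1,\lambda_2)
 =\sum(q^2t)^{c(N)}\,t^{c(\omega_o)}\,q^{r\,d_T(\omega_o)},
\]
the sum being over the pairs $(N,\omega_o)$ with $N(0)=\lambda_1$ and
$\lambda(N,\omega_o)=\lambda_2$. By \eqref{additive} and \eqref{count},
\[
 Z_L(t)=\sum_{\lambda_1}S(\lambda_1,L_1)\cdot
        \prod_{v\ne o}\Phi_v(t^{\deg v},1).
\]
All terms have non-negative coefficients, so they may be rearranged freely.
The function $S$ is invariant under $\Or(W)$, and is therefore symmetric by
Lemma \ref{swap}. Applying Corollary \ref{Phi} at $o$ with the parameter
$x=T$, we get
\[
 \sum_{\lambda_1}S(\lambda_1,L_1)=\sum_{\lambda_2}S(L_1,\lambda_2)
 =Z_{L_1}(q^2t)\,\Phi_o(t,q^r)=Z_{L_1}(q^2t)\prod_{k\ge1}b(\tau^k).
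\]

It remains to take the product over $v\ne o$. The series
$\Phi_v(t^{\deg v},1)$ is obtained from $\prod_kb(q^{-r}\tau^k)$ by replacing
each factor $1-u$ in the formula of Lemma \ref{siegel} by $1-u^{\deg v}$. The
points $v\neq o$ are the closed points of an affine line over $\kappa$, so
$\prod_{v\ne o}(1-u^{\deg v})=1-qu$. For even $r$, the $k$-th factor of
$Z_L(t)/Z_{L_1}(q^2t)$ is thus
\[
 b(\tau^k)\,
 \frac{(1-q^{1-r}\tau^k)(1-\eps q^{-r/2}\tau^k)}
      {(1-\tau^k)(1-\eps q^{1-r/2}\tau^k)}
 =[r-1,1]_k\,\frac{[r/2,\eps]_k}{[r/2-1,\eps]_k},
\]
and for odd $r$ it is
\[
 b(\tau^k)\,
 \frac{(1-q^{1-r}\tau^k)(1-q^{-r}\tau^{2k})}
      {(1-\tau^k)(1-q^{1-r}\tau^{2k})}
 =[r-1,1]_k\,\frac{[r,1]_{2k}}{[r-1,1]_{2k}} .
\]
Since $q^{r-2}(q^2t)=\tau$, the induction hypothesis expresses
$Z_{L_1}(q^2t)$ in terms of the same variable $\tau$. Multiplying, we obtain
the theorem.
\end{proof}

\section{A Local-Global Principle for anisotropic spaces}

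From now on, $F$ is a global field of characteristic not $2$, and $A$ is its
ring of $S$-integers, for a finite non-empty set $S$ of places containing the
archimedean ones. A subscript $\fp$ denotes completion at a maximal ideal of
$A$. Let $L$ be a quadratic $A$-space such that $V=L\otimes F$ is anisotropic.

\begin{definition}
A \emph{marked space} is a quadratic $A[T]$-space $Q$ together with an
isometry $Q/TQ\simeq L$.
\end{definition}

\begin{theorem}[Local-Global Principle]\label{LG}
Marked spaces have no non-trivial automorphisms. Their isomorphism classes
correspond bijectively, and $\Or(L)$-equivariantly, to the families $(M_\fp)$
such that $M_\fp\in\cX(V_\fp)$ and $M_\fp(0)=L_\fp$ for all $\fp$, and
$c(M_\fp)=0$ for almost all $\fp$.
\end{theorem}

\begin{proof}
By Harder's theorem \cite[Chapter VII]{Lam}, every quadratic $F[T]$-space is
extended from $F$. So the marking lifts to an isometry
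$Q\otimes F\simeq V[T]$. As $V$ is anisotropic,
\begin{equation}\label{deg}
 \deg\varphi(x)=2\deg x\qquad\text{for }x\in V[T,T^{-1}].
\end{equation}
Hence $\Or(V[T])=\Or(V)$, and the lift is unique. This proves the first
assertion. It also identifies the classes of marked spaces with the
$A[T]$-models $\Lambda$ of $V(T)$ such that $\Lambda\otimes F=V[T]$ and
$\Lambda(0)=L$.

Any such $\Lambda$ lies between $aL[T]$ and $a^{-1}L[T]$ for some $a\ne0$ in
$A$. Put $\Lambda_\fp=\Lambda\otimes_AA_\fp$, and let $M_\fp$ be its
localization at the prime $\fp A_\fp[T]$. Being projective, $\Lambda_\fp$ is
equal to $M_\fp\cap V_\fp[T]$, the module of sections of $\cE_{M_\fp}$ over
the affine line. Thus the $M_\fp$ determine $\Lambda$. Since $Z_{L_\fp}$ has
constant term $1$, we have $c(M_\fp)=0$ exactly when
$\Lambda_\fp=L_\fp[T]$.

Conversely, a family $(M_\fp)$ as in the statement defines modules
$\Lambda_\fp$ which lie between $aL_\fp[T]$ and $a^{-1}L_\fp[T]$ for a single
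$a$. The Chinese remainder theorem, applied to $a^{-1}L[T]/aL[T]$, gives a
finitely generated $A[T]$-module $\Lambda$ with
$\Lambda\otimes_AA_\fp=\Lambda_\fp$ for all $\fp$. It is a model with
$\Lambda(0)=L$, because this holds after the faithfully flat extension
$A\to A[1/a]\times\prod_{\fp\mid a}A_\fp$.
\end{proof}

\begin{definition}
The \emph{conductor} of $Q$ is the ideal $\fc(Q)=\prod_\fp\fp^{c(M_\fp)}$.
\end{definition}

\begin{lemma}\label{intrinsic}
Let $Q^-=\{x\in Q[T^{-1}]:\deg\varphi(x)<0\}$. The $A$-module
$\Delta(Q)=Q[T^{-1}]/(Q+Q^-)$ has finite length, and its order ideal is
$\fc(Q)^2$. In particular, $\fc(Q)$ does not depend on the marking. The space
$Q$ is extended from $A$ if and only if $\fc(Q)=A$.
\end{lemma}

\begin{proof}
By \eqref{deg}, $Q^-=\Lambda[T^{-1}]\cap T^{-1}V[T^{-1}]$. So $\Delta(Q)$ is a
torsion $A$-module. By flatness, $\Delta(Q)\otimes A_\fp$ is the \v Cech group
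$H^1(\cE_{M_\fp}(-1))$ for the standard covering of the projective line. This
proves the first two assertions. Finally, $\fc(Q)=A$ if and only if
$\Lambda=L[T]$, and by the uniqueness of the lift this holds if and only if
$Q$ is extended.
\end{proof}

\begin{remark}
The simplest non-extended spaces are as follows. Suppose that
$L_\fp=H\perp L_1$ and that $u\in L_1$ is a primitive isotropic vector. Take
$\Lambda_\fp=E_{Tu/\pi}(L_\fp[T])$, and leave $L[T]$ unchanged at the other
primes. The vector $Tu/\pi$ has a non-zero principal part only at infinity,
and \eqref{additive} shows that the conductor is $\fp$. No such elementary
transformation exists over $F[T]$, because $V$ is anisotropic.
\end{remark}

\section{The mass formula}

In this section, we combine Theorems \ref{local} and \ref{LG} to obtain the
main result, and then apply it to $\Z[T]$.

Let $\zeta_A(s)$ and $L_A(s,\chi)$ be the usual Euler products over the
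maximal ideals of $A$. Put
\[
 \xi(w,d)=\frac{\zeta_A(w-d)}{\zeta_A(w+d)},\qquad
 \xi(w,d,\chi)=\frac{L_A(w-d,\chi)}{L_A(w+d,\chi)} .
\]
If $L$ has even rank, $\chi$ denotes the character of its discriminant
algebra, so that $\chi(\fp)=\eps(L_\fp)$.

\begin{theorem}\label{main}
Let $L$ be an anisotropic quadratic $A$-space of rank $n\ge3$. For each
non-zero ideal $\fc$, the number $a(\fc)$ of classes of marked spaces with
conductor $\fc$ is finite. The series $Z(s)=\sum_\fc a(\fc)\,|A/\fc|^{-s}$
converges for $\operatorname{Re}s>2n-4$. With $w=s-n+2$, we have
\[
 Z(s)=
 \begin{cases}
 \displaystyle\prod_{k\ge1}\Bigl(\xi(kw,m-1,\chi)
     \prod_{j=1}^{m-1}\xi(kw,2j-1)\Bigr)&\text{if }n=2m,\\[3ex]
 \displaystyle\prod_{k\ge1}\prod_{j=1}^{m}
     \xi(2kw,2j-1)\,\xi\bigl((2k-1)w,2j-2\bigr)&\text{if }n=2m+1.
 \end{cases}
\]
It continues meromorphically to $\operatorname{Re}s>n-2$. If $\Or(L)$ is
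finite, then
\begin{equation}\label{mass}
 \sum_{Q}\frac{|A/\fc(Q)|^{-s}}{|\Or(Q)|}=\frac{Z(s)}{|\Or(L)|},
\end{equation}
where $Q$ runs through the isometry classes of quadratic $A[T]$-spaces with
$Q/TQ\simeq L$.
\end{theorem}

\begin{proof}
By Theorem \ref{LG}, $Z(s)=\prod_\fp Z_{L_\fp}(|A/\fp|^{-s})$. Under this
substitution, the variable $\tau$ of Theorem \ref{local} becomes
$|A/\fp|^{-w}$, and $[d,\chi(\fp)]_k$ becomes the Euler factor of
$\xi(kw,d,\chi)$. This gives the finiteness and the formula.

The factors with $d=0$ are equal to $1$. For $\operatorname{Re}w>n-2$, all the
arguments $kw\pm d$ in the other factors have real part greater than $1$. The
factors with large $k$ tend to $1$ geometrically, locally uniformly on
$\operatorname{Re}w>0$. The convergence and the continuation follow.

Finally, the classes in \eqref{mass} are the orbits of $\Or(L)$ on the classes
of marked spaces. As marked spaces have no automorphisms, the stabilizers are
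the groups $\Or(Q)$.
\end{proof}

Now let $A=\Z$. A quadratic space over $\Z[T]$ is an even unimodular lattice.
We call it positive definite if its reduction modulo $T$ is so; its rank is
then divisible by $8$. We write $c(Q)$ for the positive generator of $\fc(Q)$.

\begin{corollary}
Let $n$ be a positive multiple of $8$. There are finitely many classes of
positive definite even unimodular $\Z[T]$-lattices of rank $n$ with a given
conductor, and the mass formula \eqref{intro} holds.
\end{corollary}

\begin{proof}
The character $\chi$ is trivial, so $Z(s)$ depends only on $n$. Sum
\eqref{mass} over the finitely many classes $L$, and use the classical formula
$\sum_L|\Or(L)|^{-1}=\mu_n$ (see \cite[Chapter V]{Se}).
\end{proof}

For example, for $L=E_8$ we find
\[
 Z(s)=1+\frac{3150}{2^s}+\frac{218400}{3^s}+\frac{7529760}{4^s}+\cdots .
\]
So the lattices of rank $8$ and conductor $2$ have total mass $1/221184$.

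\begin{theorem}\label{asym}
Let $n$ be a positive multiple of $8$, and let $\rho_n>0$ be the residue of
$Z(s)$ at $s=2n-4$. As $X\to\infty$, the number of isometry classes of
positive definite even unimodular $\Z[T]$-lattices of rank $n$ with
$c(Q)\le X$ is asymptotic to
\[
 \frac{\mu_n\,\rho_n}{n-2}\,X^{2n-4}.
\]
All but $o(X^{2n-4})$ of them have $\Or(Q)=\{\pm1\}$, and in particular are
indecomposable.
\end{theorem}

\begin{proof}
Put $\nu=2n-4$. By Theorem \ref{main}, $Z(s)=\zeta(s-\nu+1)\,G(s)$, where
$G(s)=\sum g(j)j^{-s}$ converges absolutely for $\operatorname{Re}s>\nu-1$,
and $G(\nu)=\rho_n>0$. By dominated convergence,
\begin{equation}\label{sum}
 \sum_{c\le X}a(c)=\sum_jg(j)\sum_{i\le X/j}i^{\nu-1}
 \sim\frac{\rho_n}{\nu}X^\nu .
\end{equation}

Fix $L$ and $\sigma\in\Or(L)$ with $\sigma\ne\pm1$. Let $a^\sigma(c)$ be the
number of classes of marked spaces of conductor $c$ which are fixed by
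$\sigma$. By Theorem \ref{LG}, the function $a^\sigma$ is multiplicative.

\medskip\noindent\textbf{Claim:} $a^\sigma(p)\le a(p)/2$ for all large primes
$p$.

\smallskip\noindent\emph{Proof of the Claim.}
Let $M\in\cX(V_p)$ satisfy $M(0)=L_p$ and $c(M)=1$. By \eqref{four}, the
lattice $M\cap V_p$ has index at most $p^2$ in $L_p$. It is not $L_p$, since
otherwise $M=L_p\otimes D$. So its image $\Pi$ in $L/pL$ is a non-zero proper
subspace. If $\gamma\in\SO(L_p)$ and $\sigma$ fixes $\gamma M$, then
$\gamma^{-1}\sigma\gamma$ stabilizes $\Pi$.

The last condition defines a closed subset of the algebraic group $\SO(L/pL)$,
by equations of bounded degree. For large $p$ we have
$\sigma\not\equiv\pm1\bmod p$, and this subset is proper. Indeed, otherwise
$\Pi$ would be stable under all conjugates of $\sigma$ over
$\overline{\mathbb F}_p$. The group generated by these conjugates meets the
almost simple group $\SO_n$ in a non-central normal subgroup. So it contains
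$\SO_n$, which acts irreducibly, a contradiction. The subset therefore
contains a proportion $O(1/p)$ of the $\mathbb F_p$-points, uniformly in
$\Pi$. Since $\SO(L_p)\to\SO(L/pL)$ is onto, $\sigma$ fixes a proportion
$O(1/p)$ of the $\SO(L_p)$-orbit of $M$. Summing over the orbits proves the
Claim.

\medskip
Let $\mathcal P$ be a finite set of large primes. Then $a^\sigma$ is bounded
by the multiplicative function obtained from $a$ by halving $a(p)$ for
$p\in\mathcal P$, and keeping its values at all other prime powers. The
argument for \eqref{sum} applies to this function, and gives
\[
 \limsup_{X\to\infty}X^{-\nu}\sum_{c\le X}a^\sigma(c)
 \le\frac{\rho_n}{\nu}\prod_{p\in\mathcal P}
 \Bigl(1-\frac{a(p)\,p^{-\nu}}{2Z_{L_p}(p^{-\nu})}\Bigr).
\]
By Theorem \ref{local}, $a(p)p^{-\nu}\sim1/p$ and $Z_{L_p}(p^{-\nu})\to1$. So
the product tends to $0$ as $\mathcal P$ grows, and
$\sum_{c\le X}a^\sigma(c)=o(X^\nu)$. This proves the second assertion.

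By Burnside's lemma and \eqref{sum}, the number of classes with $Q/TQ\simeq L$
and $c(Q)\le X$ is asymptotic to $2\rho_nX^\nu/(\nu\,|\Or(L)|)$. Summing over
$L$ gives the first assertion.
\end{proof}

\begin{remark}\label{odd}
Let $L$ be an odd positive definite unimodular $\Z$-lattice of rank $n\ge3$.
The patching argument of \S5 applies equally to the unimodular symmetric
bilinear $\Z[T]$-modules $Q$ which reduce to $L$. By \eqref{four} and
self-duality, $\Delta(Q)$ has odd order exactly when $\Lambda_2=L_2[T]$. Hence
the $Q$ with $|\Delta(Q)|$ odd satisfy \eqref{mass}, with $Z(s)$ formed for
$A=\Z[1/2]$. We have not determined the missing factor at $2$.
\end{remark}

\end{document}
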